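\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\heat}{(\partial_t-\Delta)}

\begin{document}

\title[Ricci flow with surgery via the maximum principle]{Ricci flow with surgery in higher dimensions via the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Brendle's theorem on Ricci flow with surgery in dimension $n \geq 5$, and of the resulting connected sum decomposition. The pinching estimates follow from one scalar differential inequality. Together with the second Bianchi identity, they yield a pointwise gradient estimate by the maximum principle. At equally spaced times, we cut a maximal family of necks of one fixed radius, and we show that the only singularities left are round points. The proof uses no noncollapsing estimate, no Harnack inequality, no theory of ancient solutions, and no Canonical Neighborhood Theorem.
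\end{abstract}
\maketitle

\section{Introduction}

The Ricci flow was introduced by Hamilton \cite{Hamilton1}, who showed that it makes a three-manifold of positive Ricci curvature round. Convergence theorems in higher dimensions were obtained by Huisken \cite{Huisken}, B\"ohm and Wilking \cite{Bohm-Wilking}, and Brendle and Schoen \cite{Brendle-Schoen}, among others. Curvature conditions that allow connected sums also allow necks to pinch off, and then surgery is needed. Hamilton \cite{Hamilton2} devised a surgery procedure for four-manifolds with positive isotropic curvature (PIC). Perelman \cite{Perelman1},\cite{Perelman2} constructed the flow with surgery in dimension $3$, and Chen and Zhu \cite{Chen-Zhu} used his methods to complete Hamilton's argument.

The first result of this kind in higher dimensions is due to Brendle \cite{Brendle1}. Let $PIC2$ be the cone of algebraic curvature tensors with nonnegative complex sectional curvature, let $\owedge$ be the Kulkarni-Nomizu product, and put
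\[\mathcal{C} = \{S + H \owedge \id: S \in PIC2, \ \Ric_0(S)=0, \ \tr(H) \, \id - (n-4) H \geq 0\}.\]
By a non-trivial incompressible space form in $M$ we mean an embedded hypersurface, one-sided or two-sided, which is diffeomorphic to $S^{n-1}/\Gamma$ with $\Gamma \neq 1$ and whose fundamental group injects into $\pi_1(M)$. Our purpose is to give a simpler proof of the following two theorems.

\begin{theorem}[S.~Brendle \cite{Brendle1}]
\label{main}
Let $(M,g_0)$ be a compact connected manifold of dimension $n \geq 5$ with curvature tensor everywhere in the interior of $\mathcal{C}$. This condition is preserved by the Ricci flow. If, in addition, $M$ has no non-trivial incompressible space forms, then $(M,g_0)$ is the initial condition of a Ricci flow with surgery which has finitely many surgeries, each on a neck $S^{n-1} \times I$, and which is extinct after a finite time.
\end{theorem}

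\begin{theorem}[S.~Brendle \cite{Brendle1}]
\label{topology}
If $M$ satisfies all the hypotheses of Theorem \ref{main}, then $M$ is diffeomorphic to a finite connected sum of quotients of $S^n$ and compact quotients of $S^{n-1} \times \mathbb{R}$ by standard isometries.
\end{theorem}

These results have since been extended to all PIC metrics: by Brendle \cite{Brendle2} for $n \geq 12$, by Chen \cite{Chen} for $n \geq 9$, by Cho \cite{Cho} for $n=7,8$, and by Brendle and Tsiamis \cite{Brendle-Tsiamis} for all $n \geq 5$. Chow and Wang \cite{Chow-Wang} obtained the topological classification for $n=5,6$ using minimal two-spheres. All the surgery constructions just mentioned rest on Perelman's scheme. This involves a structure theory for ancient $\kappa$-solutions, a Canonical Neighborhood Theorem, an analysis of the standard solution, and an induction which carries noncollapsing and canonical neighborhoods through the surgeries.

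For the cone $\mathcal{C}$, two observations make this scheme unnecessary. We have not found either of them in the literature.

First, the pinching estimate gives $\Ric \leq (\frac{1}{n-1}+o(1)) \, \scal$ where the curvature is large, which is sharp on the cylinder. For $n \geq 5$, this bound and the second Bianchi identity suffice to prove $|DR| \leq C \, \scal^{3/2}$ by the maximum principle. The model for this step is the gradient estimate of Huisken and Sinestrari \cite{Huisken-Sinestrari} for two-convex mean curvature flow.

Second, there is no need to wait for a singularity and then search for a neck. We fix a small radius $h$ and, at equally spaced times, cut as many necks of radius $h$ as possible. If a point of much smaller curvature scale were almost cylindrical, the strong maximum principle would trace it back to a neck of radius $h$ that had been left uncut. So the regions of high curvature stay strictly pinched, and they become round as in \cite{Hamilton1}.

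\begin{remark}
As in \cite{Hamilton2} and \cite{Huisken-Sinestrari}, our surgeries take place while the metric is smooth, whereas in \cite{Brendle1} they take place at singular times. The necks can be required to be as small, and as close to a long cylinder, as we please. A component disappears either by shrinking to a round point, or by being discarded as a sphere bundle over $S^1$ of large curvature. We do not reprove the Canonical Neighborhood Theorem of \cite{Brendle1}, and we make no claim for $n=4$ or for general PIC metrics.
\end{remark}

Besides basic facts about the Ricci flow, including Shi's local derivative estimates \cite{Shi}, we quote the following results.
\begin{itemize}
\item[(A)] The cone $PIC2$ is invariant under Hamilton's ODE $\frac{d}{dt} R = Q(R)$. A compact manifold of dimension at least $4$ with curvature in the interior of $PIC2$ shrinks to a round point under the Ricci flow, and so is diffeomorphic to a spherical space form (\cite{Brendle-Schoen}; see also \cite{Brendle-book}).
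\item[(B)] A compact $n$-manifold with positive isotropic curvature has $\pi_i=0$ for $2 \leq i \leq \frac{n}{2}$ (Micallef and Moore \cite{Micallef-Moore}).
\item[(C)] A non-trivial perfect finite group acting freely and orthogonally on a sphere is isomorphic to $SL(2,5)$ (Zassenhaus; see \cite{Meierfrankenfeld}).
\end{itemize}

In Section \ref{inequality}, we describe Brendle's cones by scalar functions and derive a differential inequality for them. In Section \ref{surgery}, we define the flow with surgery and prove the pinching estimates. Section \ref{derivatives} contains the derivative estimates. In Section \ref{necks}, we pass from cylindrical curvature to embedded necks, following Hamilton. In Section \ref{singularities}, we show that all singularities are round. The appendix deals with quotient necks.

\section{A differential inequality for the curvature tensor}
\label{inequality}

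Throughout, $n \geq 5$. Let $I = \frac{1}{2} \, \id \owedge \id$ be the curvature tensor of the unit sphere. We write
\[R = W + Z \owedge \id + kI, \qquad k = \frac{\scal}{n(n-1)}, \qquad Z = \frac{\Ric_0}{n-2},\]
where $W$ is the Weyl tensor. Let $\lambda \geq 0$ be the largest eigenvalue of $Z$, and let $w \geq 0$ be the least number such that $W+wI \in PIC2$. Thus, $-w$ is the minimum of $W(\xi,\bar{\xi})$ over all decomposable complex two-vectors $\xi$ with $I(\xi,\bar{\xi})=1$.

\begin{definition}
For $\mu \geq 0$, we put
\[f_\mu = k - w - m\lambda, \qquad \text{where } m = \tfrac{1}{2} (n-4+n\mu).\]
With $a = \frac{n}{2} \lambda$, we have $f_\mu = f_0 - \mu a$.
\end{definition}

The set $\{f_\mu \geq 0\}$ is the cone $\mathcal{C}_{\sigma,0}$ of \cite{Brendle1} with $\sigma = \frac{2}{1+\mu}$. On the cylinder $S^{n-1} \times \mathbb{R}$, we have $f_1=0$ and $f_0>0$.

\begin{lemma}
\label{cone}
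The cone $\mathcal{C}$ equals $\{f_0 \geq 0\}$, its interior is $\{f_0>0\}$, and $|R| \leq C(n) \, k$ on $\mathcal{C}$. If $f_0>0$, then $R$ has positive isotropic curvature. If $f_1>0$, then $R$ lies in the interior of $PIC2$.
\end{lemma}

\textbf{Proof.}
The decompositions $R = S + H \owedge \id$ with $\Ric_0(S)=0$ are given by $S = W+sI$ and $H = Z + \frac{k-s}{2} \, \id$. Here $S \in PIC2$ if and only if $s \geq w$, and the least eigenvalue of $\tr(H) \, \id - (n-4)H$ is $2(k-s)-(n-4)\lambda$. Hence $\mathcal{C} = \{f_0 \geq 0\}$. The interior is as claimed because $f_0(R+sI) = f_0(R)+s$. On $\mathcal{C}$, we have $w+\lambda \leq Ck$. Moreover, $|Z| \leq C\lambda$, and $|W| \leq Cw$ since $W+wI$ has nonnegative sectional curvature.

The trace of $Z$ over an $l$-plane is at least $-(n-l)\lambda$. Taking $l=4$ and $l=2$, we see that $Z \owedge \id + (k-w)I$ has isotropic curvature at least $4f_0$ and curvature operator at least $f_1$. Adding $W+wI$ gives the remaining statements. \\

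Under the Ricci flow, $D_t R = \Delta R + Q(R)$. Differential inequalities for $f_\mu$ are meant in the barrier sense: at each point, they hold for a smooth function which touches $f_\mu$ from above. The weak and strong maximum principles apply to such inequalities. The next result is a scalar version of the invariance of the cones in \cite{Brendle1}.

\begin{proposition}
\label{evolution}
Let $c_\mu = (n-1)(k+w)+m\lambda$. Along the Ricci flow,
\[\heat f_\mu \geq 2c_\mu f_\mu + 2 \min\{\mu,|1-\mu|\}^2 \, a^2.\]
In particular, on a compact manifold the condition $f_0>0$ is preserved.
\end{proposition}

\textbf{Proof.}
Write $(S*H)_{ik} = \sum_{j,l} S_{ijkl} H_{jl}$. The components of $Q(R)$ are given by the standard formulas (cf. \cite{Bohm-Wilking}, Section 2)
\begin{align*}
\dot{k} &= 2(n-1)k^2 + \tfrac{2(n-2)^2}{n(n-1)} \, |Z|^2, \\
\dot{Z} &= 2(n-2)kZ + 2 \, W*Z - 4Z^2 + \tfrac{4}{n} \, |Z|^2 \, \id, \\
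\dot{W} &= Q(W) + (n-2) \, Z \owedge Z + 2 \, Z^2 \owedge \id - \tfrac{1}{n-1} \, |Z|^2 \, \id \owedge \id.
\end{align*}
At a given point, choose $\xi$ realizing $w$ and a unit vector $e$ with $Ze = \lambda e$. Extend them by parallel transport along radial geodesics and in time. Then $k+W(\xi,\bar{\xi})-mZ(e,e)$ touches $f_\mu$ from above, and $\partial_t-\Delta$ applied to it equals $\dot{k}+\dot{W}(\xi,\bar{\xi})-m\dot{Z}(e,e)$ at the given point.

Put $S = W+wI$ and $A = \lambda \, \id - Z$. The eigenvalues $a_i$ of $A$ are nonnegative and have sum $2a$. Let
\[X = \max_{i \neq j} \, (a_i+a_j)(2a-a_i-a_j), \qquad Y = \sum_{p \neq q} a_p a_q.\]
Then $0 \leq X \leq a^2$, $Y \geq 2X$, and $|Z|^2 = n(n-1)\lambda^2 - Y$. Hence
\[\tfrac{1}{2} \dot{k} = (n-1)k^2 + (n-2)^2 \lambda^2 - \tfrac{(n-2)^2}{n(n-1)} \, Y.\]
Since $W*Z = S*Z+wZ$ and $S*Z = (n-1)w\lambda \, \id - S*A$, we have
\[\tfrac{1}{2} \dot{Z}(e,e) = (n-2)k\lambda + nw\lambda + 2(n-2)\lambda^2 - \tfrac{2}{n} \, Y - (S*A)(e,e).\]
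Next, $Q(S) = Q(W)+2(n-1)w^2 I$, and $Q(S)(\xi,\bar{\xi}) \geq 0$ by (A) because $S(\xi,\bar{\xi})=0$. The operator $\frac{1}{2}(\dot{W}-Q(W))$ is diagonal in the basis $e_i \wedge e_j$ of eigenvectors of $A$, with eigenvalues
\[(n-4) a_i a_j - (a_i+a_j)(2a-a_i-a_j) + \tfrac{1}{n-1} \, Y.\]
Therefore,
\[\tfrac{1}{2} \dot{W}(\xi,\bar{\xi}) \geq -(n-1)w^2 - X + \tfrac{1}{n-1} \, Y.\]
We combine the three formulas. The coefficient of $Y$ is $\frac{1}{n}(2m-n+4) = \mu$. Moreover,
\[(n-1)(k^2-w^2) - m\lambda \, ((n-2)k+nw) = c_\mu f_\mu + m^2 \lambda^2,\]
and $(m-n+2)^2 \lambda^2 = (1-\mu)^2 a^2$. Thus,
\begin{equation}
\label{refined}
\tfrac{1}{2} \heat f_\mu \geq c_\mu f_\mu + (1-\mu)^2 a^2 + \mu Y - X + m \, (S*A)(e,e).
\end{equation}
The last term is nonnegative, as $S$ has nonnegative sectional curvature. Finally, $\mu Y - X \geq (2\mu-1)X$. This is at least $0$ if $\mu \geq \frac{1}{2}$, and at least $(2\mu-1)a^2$ if $\mu \leq \frac{1}{2}$. The assertion follows. \\

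We need two consequences. The first plays the role of the splitting theorem in \cite{Brendle1}.

\begin{proposition}
\label{rigidity}
Let $g(t)$, $t \in (-T,0]$, be a Ricci flow on a connected, possibly incomplete, manifold, with $f_0>0$ and $f_1 \geq 0$. If $f_1$ vanishes somewhere at time $0$, then the flow is locally isometric to a shrinking round cylinder.
\end{proposition}

\textbf{Proof.}
By the strong maximum principle, $f_1$ vanishes identically. So $a=f_0>0$, and (\ref{refined}) gives $Y=0$ and $(S*A)(e,e)=0$ for every unit vector $e \in \ker A$. Hence $A = 2a \, v \otimes v$ for a unit vector $v$, and $S(e,v,e,v)=0$ for all $e \perp v$. Taking the trace gives $w=0$, so $W=0$ and $k=(n-2)\lambda$. This means that $R$ is the curvature tensor of a cylinder with axis $v$, and $\Ric = nk \, (\id - v \otimes v)$. Evaluating $D_t \Ric = \Delta \Ric + 2 \, R*\Ric$ on $(v,v)$ gives $0 = 2nk \, |Dv|^2$. Thus the metric splits locally, and the cross-section has constant curvature by Schur's lemma. \\

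The second consequence improves the pinching in small steps, in the manner of \cite{Bohm-Wilking} and \cite{Brendle1}.

\begin{lemma}
\label{step}
Given $\theta>0$ and a compact interval $J \subset (0,\infty) \setminus \{1\}$, there is $\gamma>0$ with the following property. Let $\mu,\mu' \in J$ with $\mu < \mu' \leq \mu+\gamma$, and let $\Lambda>0$. Then $\heat f_{\mu'}>0$ at every point where
\[f_0 \geq \theta k > 0, \qquad f_\mu \geq -\Lambda, \qquad f_{\mu'} \leq -2\Lambda.\]
\end{lemma}

\textbf{Proof.}
At such a point, $\Lambda \leq f_\mu - f_{\mu'} \leq \gamma a$, so $f_{\mu'} \geq -\Lambda-\gamma a \geq -2\gamma a$. Also $\theta k \leq f_0 \leq \mu' a$, so $0 \leq c_{\mu'} \leq Ca$. By Proposition \ref{evolution}, $\heat f_{\mu'} \geq (c-C\gamma) \, a^2$, where $c,C>0$ depend only on $n$, $\theta$, and $J$. \\

\section{The flow with surgery and its pinching estimates}
\label{surgery}

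Let $\bar{g}_r = dz^2 + r^2 g_{S^{n-1}}$ and $\bar{g} = \bar{g}_1$. For $0 < \delta \leq \frac{1}{4}$, a \emph{$\delta$-neck of radius $h$} is an embedded copy of $S^{n-1} \times [-\delta^{-1},\delta^{-1}]$ on which $h^{-2} g$ is $\delta$-close to $\bar{g}$ in $C^{[1/\delta]}$.

We cap off necks by a conformal change, as in \cite{Hamilton2} and \cite{Brendle1}. By scaling, assume $h=1$. Fix a smooth nondecreasing function $\omega$ with $\omega=0$ for $z \leq 0$, $\omega>0$ for $z>0$, and $\omega=1$ for $z \geq 1$. Define $\varphi$ by
\[\varphi(0)=0, \qquad \varphi'(z) = \tanh \int_0^z \omega.\]
Fix also a cutoff function $\chi$ with $\chi=1$ for $z \leq \frac{1}{2}$ and $\chi=0$ for $z \geq 1$. To perform surgery, we delete $S^{n-1} \times (-1,1)$. At each of the two boundary spheres, we shift and, if necessary, reflect the coordinate $z$, so that the sphere is $\{z=0\}$ and the deleted part is $\{0<z<2\}$. We then attach the \emph{cap} $(S^{n-1} \times [0,\infty)) \cup \{\infty\}$ with the metric
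\[\tilde{g} = e^{-2\varphi} \, (\chi g + (1-\chi) \bar{g}).\]
For $z \geq 1$, the function $e^{-\varphi}$ is a multiple of $1/\cosh(z-z_1)$ for some $z_1$. So $\tilde{g}$ is round there and is smooth at the \emph{tip} $\infty$. The cap is a closed ball with polar coordinates $e^{-z} p$, $p \in S^{n-1}$.

\begin{lemma}
\label{cap}
There are constants $\delta_0 \in (0,\frac{1}{4}]$ and $K_0 \geq 1$, depending only on $n$, such that surgery on a $\delta$-neck of radius $1$ with $\delta \leq \delta_0$ has the following properties.
\begin{itemize}
\item[(i)] Each cap has diameter at most $K_0$ and satisfies
\[\tfrac{1}{2} \leq k \leq K_0, \qquad |DR|+|D^2 R| \leq K_0, \qquad f_{1/2} > \tfrac{1}{8} k.\]
At the tip, $f_1 \geq 1$.
\item[(ii)] For each of the functions $k$ and $f_\mu$, $0 \leq \mu \leq 1$, the minimum on a cap is at least the minimum on the neck before surgery.
\end{itemize}
\end{lemma}

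\textbf{Proof.}
Consider first the model $e^{-2\varphi} \bar{g}$. Its tangential sectional curvature is $\kappa = e^{2\varphi}(1-\varphi'^2)$, and its radial sectional curvature is $e^{2\varphi} \varphi'' = \omega\kappa$. Since $\kappa' = 2\varphi'(1-\omega)\kappa$, we have $\kappa \geq 1$. Moreover, $w=0$ and $\lambda = \frac{1}{n}(1-\omega)\kappa$. Hence
\[k = \frac{n-2+2\omega}{n} \, \kappa, \qquad f_\mu = \frac{1-\mu+(1+\mu)\omega}{2} \, \kappa.\]
The cap equals the model for $z \geq 1$ and is $C^4$-close to it elsewhere, so (i) follows. For any $z_0>0$, the model values of $k$ and $f_\mu$ on $\{z \geq z_0\}$ exceed those of $\bar{g}$ by at least $\frac{1}{n} \omega(z_0)$. This gives (ii) on $\{z \geq z_0\}$ once $\delta$ is small in terms of $z_0$.

It remains to consider $0<z \leq z_0$, where $\tilde{g} = e^{-2\varphi} g$. Let $o(1)$ denote quantities which tend to zero as $z_0,\delta \to 0$. Since $\omega$ is nondecreasing, $\varphi+\varphi' = o(1) \, \varphi''$. In orthonormal frames, $\tilde{R} = e^{2\varphi}(R + E \owedge \id)$, where
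\[E = D^2 \varphi + d\varphi \otimes d\varphi - \tfrac{1}{2} |d\varphi|^2 \, \id = \varphi'' \, (dz \otimes dz + o(1)).\]
Put $P = Z+\frac{k}{2} \, \id$, so that $f_\mu = (1+\frac{m}{2})k - w - m \, \lambda_{\max}(P)$. Adding $E \owedge \id$ to $R$ leaves $w$ unchanged, replaces $P$ by $P+E$, and increases $k$ by $(\frac{2}{n}+o(1)) \, \varphi''$. As $P+E$ is close to $\frac{1}{2} \, \id - dz \otimes dz$, a top unit eigenvector $e$ of $P+E$ has $dz(e)=o(1)$. Hence
\[\lambda_{\max}(P+E) = P(e,e)+E(e,e) \leq \lambda_{\max}(P) + o(1) \, \varphi''.\]
So both $k$ and $f_\mu$ increase by at least $\frac{1}{n} \varphi''$. The factor $e^{2\varphi}$ changes them only by $o(1) \, \varphi''$. This proves (ii). \\

From now on, $(M,g_0)$ is compact and connected with $f_0>0$. We fix $\delta \leq \delta_0$, and then $\tau>0$ so small that $\bar{g}_r$ is $\frac{\delta}{2}$-close to $\bar{g}$ whenever $|r^2-1| \leq 2(n-2)\tau$.

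\begin{definition}
Let $h>0$. A \emph{ring} is a component which is diffeomorphic to the mapping torus of an isometry of $S^{n-1}$ and satisfies $k \geq \frac{1}{2} h^{-2}$. An \emph{$h$-flow} starting from $(M,g_0)$ is constructed as follows. The \emph{surgery times} are the positive multiples of $\tau h^2$. Between them, each component evolves by the Ricci flow; if it becomes singular, it is dropped. At each surgery time, we discard all rings, choose a maximal family of pairwise disjoint $\delta$-necks of radius $h$, and perform surgery on all necks of the family.
\end{definition}

Each family is finite, for volume reasons, so an $h$-flow exists for every $h$. The substance of Theorem \ref{main} is that, for small $h$, only round points are dropped.

Every component descends from $M$ through a finite chain of compact Ricci flows, and we apply the maximum principle along this chain. Since $\heat k \geq 2(n-1)k^2$ and surgery does not decrease $\min k$, we have $k \geq k_0 := \min_{(M,g_0)} k > 0$, and nothing is left after time $\frac{1}{2(n-1)k_0}$. Consequently, \emph{every $h$-flow becomes extinct in finite time, after finitely many surgeries.}

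A surgery is undone by joining two components by a connected sum, or by taking the connected sum of one component with the mapping torus of an isometry of $S^{n-1}$. So every component $N$ is a connected summand of $M$. In particular, if $M$ has no non-trivial incompressible space forms, then neither does $N$: the connected sum can be formed away from a given hypersurface, and $\pi_1(N)$ is a free factor of $\pi_1(M)$.

\begin{theorem}
\label{pinching}
There are constants $\theta>0$ and $C_\varepsilon$, $\varepsilon>0$, independent of $h$, such that every $h$-flow satisfies
\[f_0 \geq \theta k, \qquad f_1 \geq -\varepsilon k - C_\varepsilon.\]
\end{theorem}

\textbf{Proof.}
Choose $\alpha \in (0,\frac{1}{2}]$ so small that $f_\alpha > \theta k$ on $(M,g_0)$, where $\theta = \frac{1}{4} \alpha^2$. This inequality also holds on all caps, by Lemma \ref{cap}(i). We have
\[\heat k \leq 2(n-1)k^2 + 2(n-2)^2 \lambda^2 \leq 2(n-1)k^2+8a^2.\]
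Hence, where $f_\alpha > \theta k$, Proposition \ref{evolution} gives
\[\heat (f_\alpha-\theta k) \geq 2(n-1)k \, (f_\alpha-\theta k).\]
Therefore $f_0 \geq f_\alpha > \theta k$ at all times.

Next, choose $\Lambda>0$ with $f_1 \geq -\Lambda$ on $(M,g_0)$. Given $\mu \in (\alpha,1)$, subdivide $J=[\alpha,\mu]$ by points $\alpha=\mu_0<\dots<\mu_l=\mu$ with gaps at most $\gamma$. By Lemma \ref{step}, Lemma \ref{cap}(ii), and induction on $i$, we obtain $f_{\mu_i} \geq -2^i \Lambda$. Thus $f_1 = f_\mu - (1-\mu)a \geq -2^l \Lambda - C(n)(1-\mu)k$. Taking $\mu$ close to $1$ completes the proof. \\

\section{Pointwise estimates for the derivatives of the curvature}
\label{derivatives}

In this section, $c$ and $C$ denote positive constants which depend on $(M,g_0)$ but not on $h$. We use the bounds $k \geq k_0$ and $|R| \leq Ck$ without further comment.

\begin{lemma}
\label{supersolution}
On every $h$-flow, there is a smooth function $G$ of the curvature tensor such that $c k^{\frac{3}{2}} \leq G \leq C k^{\frac{3}{2}}$ and
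\[\heat G \geq c k^{-\frac{1}{2}} |DR|^2 - C k^{\frac{5}{2}}.\]
\end{lemma}

\textbf{Proof.}
Let $U = \Ric_0$ and $\beta = n(n-1)$. We have $|U|^2 \leq \beta \, \lambda_{\max}(U)^2$ and $\lambda_{\max}(U) = (n-2)\lambda \leq k-f_1$. Let $\varepsilon>0$ be a small constant, to be fixed below in terms of $n$. By Theorem \ref{pinching}, we can choose $\Lambda>0$ so that
\[F := (1+\varepsilon) \beta k^2 - |U|^2 + \Lambda\]
satisfies $ck^2 \leq F \leq Ck^2$. We can then choose $k_1$ so that, on $\{k \geq k_1\}$,
\begin{equation}
\label{large}
U \leq (1+\varepsilon) k \, \id, \qquad 2F+|U|^2 \leq 2(1+2\varepsilon) \beta k^2.
\end{equation}
Put $v = Dk$. The evolution equations for $k$ and $U$ give
\begin{equation}
\label{power}
\heat F^{\frac{3}{4}} \geq \tfrac{3}{2} F^{-\frac{1}{4}} q - Ck^{\frac{5}{2}}, \qquad q := |DU|^2 - (1+\varepsilon) \beta |v|^2 + \frac{|DF|^2}{8F}.
\end{equation}

\textit{Step 1:} We show that $q \geq c |v|^2$ on $\{k \geq k_1\}$. The contracted Bianchi identity reads $\operatorname{div} U = \frac{1}{2}(n-1)(n-2) \, v$. As in \cite{Huisken}, it follows that
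\[D_i U_{jl} = \nu \, \big ( v_j \delta_{il} + v_l \delta_{ij} - \tfrac{2}{n} v_i \delta_{jl} \big ) + T_{ijl}, \qquad \nu = \frac{n(n-2)}{2(n+2)},\]
where all traces of $T$ vanish. Hence
\[|DU|^2 = \frac{(n-2)^2}{2(n+2)} \, \beta |v|^2 + |T|^2\]
and
\[\tfrac{1}{2} D_i F + \sum_{j,l} U_{jl} T_{ijl} = (1+\varepsilon) \beta k \, v_i - 2\nu \sum_l U_{il} v_l.\]
Pairing the last identity with $v$ and using (\ref{large}), we find
\[(\beta-2\nu) \, k |v| \leq \tfrac{1}{2} |DF| + |U| \, |T|.\]
By the Cauchy-Schwarz inequality,
\[(\beta-2\nu)^2 k^2 |v|^2 \leq \Big ( \frac{|DF|^2}{8F} + |T|^2 \Big ) (2F+|U|^2).\]
Using (\ref{large}) again, we conclude that
\[q \geq \bigg [ \frac{(n-2)^2}{2(n+2)} + \frac{1}{2(1+2\varepsilon)} \Big ( 1 - \frac{n-2}{(n+2)(n-1)} \Big )^2 - 1 - \varepsilon \bigg ] \beta |v|^2.\]
At $\varepsilon=0$, the bracket is positive: for $n \geq 6$ its first term is already at least $1$, and for $n=5$ it equals $\frac{9}{14}+\frac{625}{1568}-1 = \frac{65}{1568}$. We fix $\varepsilon>0$ so that the bracket is still positive.

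\textit{Step 2:} Everywhere, $q \geq -C|v|^2$ and $\heat k^{\frac{1}{2}} \geq \frac{1}{4} k^{-\frac{3}{2}} |v|^2$. So, if $\Lambda'$ is large, the second term in $G_0 := F^{\frac{3}{4}} + \Lambda' k^{\frac{1}{2}}$ compensates for the first on $\{k \leq k_1\}$. Together with (\ref{power}) and Step 1, this gives
\[\heat G_0 \geq c k^{-\frac{1}{2}} |v|^2 - Ck^{\frac{5}{2}}.\]
On the other hand, $\heat |R|^2 \leq -2|DR|^2+Ck^3$. By the product rule and Young's inequality,
\[\heat \big ( k^{-\frac{1}{2}} |R|^2 \big ) \leq -k^{-\frac{1}{2}} |DR|^2 + Ck^{-\frac{1}{2}} |v|^2 + Ck^{\frac{5}{2}}.\]
Hence $G = G_0 - \varepsilon' k^{-\frac{1}{2}} |R|^2$ has the required properties if $\varepsilon'>0$ is small. \\

\begin{theorem}
\label{gradient}
Every $h$-flow satisfies $|DR| \leq Ck^{\frac{3}{2}}$ and $|D^2 R| \leq Ck^2$. In particular, $|D_t R| \leq Ck^2$ between surgery times.
\end{theorem}

\textbf{Proof.}
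If $\Lambda$ is large, independently of $h$, then $|DR| < \Lambda G$ on $(M,g_0)$ and on all caps, by Lemma \ref{cap}(i). Recall that $\heat |DR| \leq Ck \, |DR|$ where $DR \neq 0$. At a first point where $|DR| = \Lambda G$, we would have
\[0 \leq \heat (|DR|-\Lambda G) \leq (C\Lambda - c\Lambda^3) \, k^{\frac{5}{2}}.\]
This is impossible for large $\Lambda$, which proves the first estimate.

Now choose $\Lambda'$ so that $G_2 := \Lambda' k^2 - k^{-1} |DR|^2 \geq k^2$. The first estimate and the standard evolution equations for $DR$ and $D^2 R$ give
\[\heat G_2 \geq k^{-1} |D^2 R|^2 - Ck^3, \qquad \heat |D^2 R| \leq Ck \, |D^2 R| + Ck^3,\]
the latter where $D^2 R \neq 0$. The same argument shows that $|D^2 R| < \Lambda G_2$ for large $\Lambda$. \\

\section{From cylindrical curvature to necks}
\label{necks}

The following result is a form of Hamilton's analysis of necks in \cite{Hamilton2}, Section C. It assumes no bound on the injectivity radius.

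\begin{proposition}
\label{neck}
Let $(N_j,g_j,x_j)$ be pointed compact connected $n$-manifolds with positive isotropic curvature and with no non-trivial incompressible space forms. Let $r \in [\frac{1}{2},2]$ and $L \geq 1$. Suppose that, uniformly on balls of any fixed radius about $x_j$, the curvature tensor converges in suitable orthonormal frames to that of $\bar{g}_r$, and $D^l R \to 0$ for each $l \geq 1$. Then, along a subsequence, one of the following holds:
\begin{itemize}
\item[(a)] There are embeddings $\Phi_j: S^{n-1} \times [-L,L] \to N_j$, with $x_j$ in the image, such that $\Phi_j^* g_j \to \bar{g}_r$ smoothly.
\item[(b)] The manifolds $N_j$ have bounded diameter, and each is diffeomorphic to the mapping torus of an isometry of $S^{n-1}$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
We suppress the index $j$ and take it to be large. Let $L' = L+100$.

\textit{Step 1:} We construct an immersion $\Phi: S^{n-1} \times [-L',L'] \to N$ with $\Phi^* g \to \bar{g}_r$. Fix $o \in S^{n-1}$. Identify the tangent spaces at $(o,0)$ and $x$ so that the curvature tensors agree in the limit, and put
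\[\Phi^+ = \exp_x \circ \exp_{(o,0)}^{-1}: (S^{n-1} \setminus \{-o\}) \times \mathbb{R} \to N.\]
The Jacobi equation shows, as in Cartan's theorem, that $(\Phi^+)^* g \to \bar{g}_r$ in $C^\infty_{loc}$. Transport the identification along a half great circle from $(o,0)$ to $(-o,0)$ and along the corresponding geodesic in $N$. This defines in the same way a map $\Phi^-$ on $(S^{n-1} \setminus \{o\}) \times \mathbb{R}$.

Near the midpoint of the half circle, $\Phi^- = \Phi^+ \circ \psi$. Here $\psi$ is an isometry between two metrics converging to $\bar{g}_r$, and its $1$-jet at the midpoint converges to that of the identity. Isometries commute with exponential maps, so $\psi$ can be continued along paths and stays smoothly close to the identity. As the equator $S^{n-2}$ is simply connected, $\psi$ extends to a fixed neighborhood of $S^{n-2} \times [-L',L']$. Interpolating between the identity and $\psi$ across this neighborhood joins $\Phi^+$ to $\Phi^-$, and gives $\Phi$.

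\textit{Step 2:} The Jacobi operator of a slice of the cylinder is its Laplacian, whose kernel consists of the constants. By the implicit function theorem, $\Phi^* g$ has a foliation by spheres of constant mean curvature which converge smoothly to the slices, and every constant mean curvature graph close to a slice is a leaf. After reparametrizing, we may assume that the leaves are $S_z = S^{n-1} \times \{z\}$.

Suppose that $\Phi(y)=\Phi(y')$, where $y \in S_z$, $y' \in S_{z'}$, and $|z|,|z'| \leq L$. Paths of length less than $90$ from $\Phi(y')$ lift through $\Phi$ to paths from $y'$. Since $S_z$ is an almost round sphere, $\Phi|_{S_z}$ lifts to an isometric immersion $\iota$ of $S_z$ with $\iota(y)=y'$. It has constant mean curvature, and its second fundamental form tends to zero with all derivatives. Its normal approaches $\pm \partial_z$, because the Ricci curvature in the normal direction tends to zero. So the projection of $\iota$ to $S^{n-1}$ is a covering, hence a diffeomorphism, and $\iota(S_z)$ is a graph close to a slice. Thus $\iota(S_z)=S_{z'}$.

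It follows that the sets $\Sigma_z = \Phi(S_z)$, $|z| \leq L$, are embedded hypersurfaces, that any two of them are equal or disjoint, and that $\Phi: S_z \to \Sigma_z$ is a covering. By (A), $\Sigma_z$ is diffeomorphic to a spherical space form. By Proposition \ref{incompressible}, $\pi_1(\Sigma_z)$ injects into $\pi_1(N)$. So $\Sigma_z$ is simply connected by hypothesis, and $\Phi|_{S_z}$ is an embedding.

\textit{Step 3:} If the $\Sigma_z$ are pairwise distinct, then (a) holds. Otherwise, since $\Phi$ is injective near each leaf, we can choose $z<z'$ with $\Sigma_z=\Sigma_{z'}$ and $z'-z$ minimal. By minimality, $\Phi$ is injective on $S^{n-1} \times [z,z')$, and the two ends approach $\Sigma_z$ from opposite sides. So the image is open and closed, and equals $N$. Thus $N$ is the mapping torus of $(\Phi|_{S_z})^{-1} \circ \Phi|_{S_{z'}}$. This map is an isometry between metrics which converge to the round metric. Along a subsequence, it converges smoothly to an element of $O(n)$, and is therefore isotopic to that element. This is case (b). \\

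\section{The singularities of the flow with surgery}
\label{singularities}

We now assume that $M$ has no non-trivial incompressible space forms. Let $K = 4K_0$, where $K_0$ is the constant in Lemma \ref{cap}.

\begin{theorem}
\label{strict}
There are constants $\eta,h_0>0$ such that, for $h \leq h_0$, every $h$-flow satisfies $f_1 \geq \eta k$ on the set $\{k = Kh^{-2}\}$.
\end{theorem}

\textbf{Proof.}
Otherwise, there are $h_j$-flows with $h_j \to 0$ and points $x_j$ at which $k=Kh_j^{-2}$ and $\limsup f_1/k \leq 0$. Rescale the flows so that the necks have radius $1$, and shift time so that $x_j$ lies in the slice at time $0$. At a surgery time, the slice means the one before surgery; this loses nothing, as $x_j$ does not lie on a newly created cap. On a fixed initial time interval, the original flows have bounded curvature and no surgeries. So the rescaled flows reach arbitrarily far into the past.

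We call a subset of the slice at time $t$ \emph{unscathed on $[t',t]$} if, when traced backward, it meets no cap created at a time in $[t',t)$. On the interior of such a set, the metrics form a smooth Ricci flow. By Theorem \ref{gradient}, we can fix $\rho>0$ with $\rho^2<\tau$ such that the following hold.
\begin{itemize}
\item If $k(y,t) \leq 2K$, then $k$ stays within a factor $2$ of $k(y,t)$ on the ball $B_{g(t)}(y,\rho)$, and continues to do so when its points are traced backward for time $\rho^2$ or until they meet a cap. Moreover, $\exp_y$ is nonsingular on the ball of radius $\rho$.
\item The tip of a cap satisfies $f_1 \geq \frac{1}{2}$ for time $\rho^2$ after its creation, as long as its component exists.
\end{itemize}
We say that a sequence of regions is \emph{asymptotic} to a shrinking cylinder if, uniformly on these regions, the curvature tensor converges in suitable frames to that of the cylinder at the corresponding time, and $D^l R \to 0$ for each $l \geq 1$.

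\textit{Step 1:} Suppose that $k(y_j,t_j) \to k_\infty \in (0,K]$, that $\limsup f_1(y_j,t_j) \leq 0$, and that $B_{g(t_j)}(y_j,\rho)$ is unscathed on $[t_j-\rho^2,t_j]$. We claim that
\[B_{g(t_j)}(y_j,\tfrac{1}{2} \rho) \times [t_j-\tfrac{1}{4} \rho^2,t_j]\]
is asymptotic to the shrinking cylinder with $k=k_\infty$ at the final time. To see this, pull the flows back by $\exp_{y_j}$ at time $t_j$. By Shi's estimates, any subsequence has a further subsequence converging smoothly to a Ricci flow on a ball of radius $\rho$. Since $h_j \to 0$, Theorem \ref{pinching} gives $f_0 \geq \theta k>0$ and $f_1 \geq 0$ in the limit. Also, $f_1=0$ at the center at the final time. The claim follows from Proposition \ref{rigidity}.

\textit{Step 2:} Let $B_j(d) = B_{g(0)}(x_j,d)$. For $T \leq 0$, consider the following statement.
\begin{itemize}
\item[$(*)_T$] For each $d$, the ball $B_j(d)$ is unscathed on $[T,0]$ for large $j$, and $B_j(d) \times [T,0]$ is asymptotic to the shrinking cylinder with $k=K$ at time $0$.
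\end{itemize}
Caps have $k \leq \frac{1}{4} K$. So if $k(y_j,0) \to K$, then $B_{g(0)}(y_j,\rho)$ is unscathed on $[-\rho^2,0]$. Starting at $x_j$ and applying Step 1 repeatedly, we obtain $(*)_0$.

\textit{Step 3:} We show that $(*)_T$ implies $(*)_{T-\rho^2/4}$. The interval $[T-\rho^2,T)$ contains at most one surgery time $s_j$. Suppose that, for some $d$ and infinitely many $j$, a cap created at time $s_j$ meets $B_j(d)$. For every $d'$ and large $j$, we have $k \leq 4K$ on $B_j(d') \times (s_j,0]$. So the metrics on this set are uniformly equivalent, with a constant independent of $d'$. Since the cap has diameter at most $K_0$, it lies in $B_j(d')$ for some fixed $d'$. But its tip has $f_1 \geq \frac{1}{2}$ at time $T$, contrary to $(*)_T$.

Thus, for each $d$, the ball $B_j(d)$ is unscathed on $[T-\rho^2,0]$ for large $j$. By the equivalence of the metrics, Step 1 applies at time $T$ to every sequence $y_j \in B_j(d)$. This gives $(*)_{T-\rho^2/4}$. Consequently, $(*)_T$ holds for all $T \leq 0$.

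\textit{Step 4:} The shrinking cylinder in $(*)_T$ has radius $1$ at some time $T_*<0$. Choose a surgery time $s_j \in [T_*-\tau,T_*]$. Along a subsequence, the radius of the cylinder at time $s_j$ converges to a number $r$ with $|r^2-1| \leq 2(n-2)\tau$. Let $N_j$ be the component containing $x_j$ at time $s_j$. Each ball of fixed radius about $x_j$ in $N_j$ lies in some $B_j(d)$. In particular, for large $j$ all its points survive until time $0$.

We apply Proposition \ref{neck} to $N_j$, with $L=\delta^{-1}$. In case (b), $k \to \frac{n-2}{nr^2} > \frac{1}{2}$ uniformly on $N_j$. So $N_j$ is a ring, and is discarded at time $s_j$. In case (a), $x_j$ lies on a $\delta$-neck of radius $1$. Unless $N_j$ is discarded, this neck meets one of the necks chosen at time $s_j$, by maximality. In either case, a point at bounded distance from $x_j$ is removed at time $s_j$. This is a contradiction. \\

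\begin{theorem}
\label{round}
If $h$ is sufficiently small, then every component of an $h$-flow which becomes singular shrinks to a round point.
\end{theorem}

\textbf{Proof.}
Fix $h \leq h_0$ so small that $k < K_1 := Kh^{-2}$ on $(M,g_0)$. The set $\{k \geq K_1\}$ then misses the initial slice and all newly created caps. Constants may now depend on $h$.

By Theorem \ref{strict} and the bound $a \leq Ck$, there is $\alpha>1$ such that $f_\alpha>0$ on $\{k=K_1\}$. We claim that $f_\alpha>0$ on $\{k \geq K_1\}$. Indeed, at a first zero of $f_\alpha$ in this set, we would have $k>K_1$ and $\alpha a = f_0>0$. Proposition \ref{evolution} would then give $\heat f_\alpha>0$, which is impossible.

Let $\mu>\alpha$, and choose $\Lambda>0$ with $f_\mu \geq -\Lambda$ on $\{k \leq K_1\}$. Then $f_\alpha \geq -\Lambda$ everywhere. Applying Lemma \ref{step} finitely many times with $J=[\alpha,\mu]$, as in the proof of Theorem \ref{pinching}, we obtain $f_\mu \geq -C(\mu)$. Thus $\mu a \leq k+C(\mu)$. As $\mu$ is arbitrary, it follows that
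\begin{equation}
\label{einstein}
|\Ric_0| \leq \varepsilon k + C(\varepsilon) \qquad \text{for every } \varepsilon>0.
\end{equation}

We finish as in \cite{Hamilton1}. If a component $N$ becomes singular, there are times $t_j$ with $\max_N k(\cdot,t_j) \to \infty$. Rescale $g(t_j)$ so that $\max_N k=1$. By (\ref{einstein}), $\Ric_0 \to 0$ uniformly. Since $|D^2 R| \leq C$, interpolation along geodesics gives $D\Ric_0 \to 0$, and the Bianchi identity gives $Dk \to 0$. So $\Ric \to (n-1)g$ on each ball of fixed radius about a maximum point of $k$. By Myers' argument, the diameter is bounded, and hence $k \to 1$ uniformly on $N$. In the original scale, $k>K_1$ on all of $N$ at time $t_j$, for large $j$. Therefore $f_1 \geq f_\alpha>0$ on $N$, and the assertion follows from Lemma \ref{cone} and (A). \\

\textbf{Proof of Theorems \ref{main} and \ref{topology}.}
The interior of $\mathcal{C}$ is preserved by Lemma \ref{cone} and Proposition \ref{evolution}. Now take an $h$-flow with $h$ small. We saw in Section \ref{surgery} that its curvature stays in the interior of $\mathcal{C}$, and that it becomes extinct in finite time after finitely many surgeries on $\delta$-necks. By Theorem \ref{round}, each component that disappears is a ring or shrinks to a round point. This proves Theorem \ref{main}.

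Undoing the surgeries expresses $M$ as a finite connected sum of spherical space forms and mapping tori of isometries of $S^{n-1}$. The latter are compact quotients of $S^{n-1} \times \mathbb{R}$ by standard isometries. This proves Theorem \ref{topology}. \\

\appendix

\section{Incompressibility of quotient necks}

The following result is due to Hamilton for $n=4$ (\cite{Hamilton2}, Theorem C4.1). A higher-dimensional version is proved in the appendix of \cite{Brendle1} by means of free boundary minimal disks. We deduce it from (B) and (C) by doubling.

\begin{proposition}
\label{incompressible}
Let $N$ be a compact manifold of dimension $n \geq 5$ with positive isotropic curvature. Let $\Sigma \subset N$ be an embedded hypersurface diffeomorphic to a spherical space form, with unit normal bundle $\hat{\Sigma}$. Suppose that the normal exponential map pulls back the metric of $N$ to a metric on $\hat{\Sigma} \times [0,1]$ which is sufficiently $C^2$-close to the product metric, and whose curvature tensor is sufficiently close to that of $\bar{g}_r$ for some $r \in [\frac{1}{2},2]$. Then $\pi_1(\Sigma) \to \pi_1(N)$ is injective.
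\end{proposition}

\textbf{Proof.}
Cut $N$ open along $\Sigma$, and let $\Omega$ be a component of the result. By van Kampen's theorem and the normal form theorem for amalgams and HNN extensions, it suffices to show that $\Gamma := \ker(\pi_1(\Sigma') \to \pi_1(\Omega))$ is trivial for each component $\Sigma'$ of $\partial \Omega$. This includes the one-sided case, where $\Sigma'$ double covers $\Sigma$.

Use the normal exponential map to attach an exterior collar to $\Omega$, and interpolate on the collar to the product metric. The curvature there stays close to that of the cylinder. Hence the double $\hat{\Omega}$ of $\Omega$ carries a metric of positive isotropic curvature. By (B), $\pi_i(\hat{\Omega})=0$ for $2 \leq i \leq \frac{n}{2}$. Since $\Omega$ is a retract of $\hat{\Omega}$, the same holds for $\Omega$, and $\pi_1(\Omega)$ injects into $\pi_1(\hat{\Omega})$.

The universal cover of $\hat{\Omega}$ is the union of the preimages of the two halves. Each preimage is a disjoint union of copies of the universal cover of $\Omega$. By the Hurewicz theorem, all these spaces have $H_i=0$ for $1 \leq i \leq \frac{n}{2}$. One component of the intersection of the two preimages is $S^{n-1}/\Gamma$. So the Mayer-Vietoris sequence gives
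\[H_i(S^{n-1}/\Gamma;\mathbb{Z})=0 \qquad \text{for } 1 \leq i \leq \tfrac{n}{2}-1.\]
In particular, $\Gamma$ is perfect. If $\Gamma \neq 1$, then $\Gamma \cong SL(2,5)$ by (C). This group contains the quaternion group, whose free action makes $\mathbb{R}^n$ a quaternionic vector space. Hence $4$ divides $n$, and $n \geq 8$. But then $H_3(S^{n-1}/\Gamma;\mathbb{Z}) = H_3(\Gamma;\mathbb{Z}) = \mathbb{Z}/120$, a contradiction.

\end{document}
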